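# Large sample asymptotics for Pitman–Yor and Gibbs-type mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract:** Pitman–Yor and other Gibbs-type priors are used in mixture models because they generate of order $n^\alpha$ clusters among $n$ observations. We show that this power law is lost in the posterior when the base measure has much heavier tails than the data, and we determine what replaces it. For normal location mixtures we find the exact exponents of the number of clusters and of the Hellinger contraction rate. Pitman–Yor mixtures attain the minimax exponent for every $\alpha$, and the exponent of their number of clusters does not involve $\alpha$. Normalized generalized gamma mixtures contract at the slow rate $n^{-1/(2+2\alpha)}$, even for normal data. We also locate the smoothness at which the bias of the Pitman–Yor posterior destroys the functional Bernstein–von Mises theorem. Finally, for the usual normal–inverse-Wishart base measure and data from a finite normal mixture, the Pitman–Yor posterior satisfies the same Bernstein–von Mises theorem as if the number of components were known. Its number of clusters, divided by a power of $\log n$ set by the Wishart degrees of freedom, has a gamma limit.

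*AMS subject classifications:* Primary 62G20; secondary 62F15, 62G07, 60G57.

*Keywords and phrases:* Bernstein–von Mises theorem, Gibbs-type prior, number of clusters, posterior contraction, two-parameter Poisson–Dirichlet process.

## Contents

1. Introduction
2. Contraction rates and the number of clusters
3. A functional Bernstein–von Mises theorem
4. Asymptotic behavior of the conjugate Pitman–Yor mixture

## 1. Introduction

Fix $0<\alpha<1$ and a non-atomic probability measure $H$. Let $(J_j,Z_j)$ be the points of a Poisson process with intensity $\alpha s^{-1-\alpha}ds\,H(dz)/\Gamma(1-\alpha)$, listed by decreasing $J_j$, and put

$$\mu=\sum_j J_j\delta_{Z_j},\qquad T=\sum_jJ_j,\qquad P=\mu/T. \tag{1.1}$$

Then $Ee^{-\mu(q)}=\exp(-\int q^\alpha dH)$ for $q\ge0$. If the law of $\mu$ is multiplied by a weight $w(T)$ of mean one, the law of $P$ is a Gibbs-type prior [9, 19]. The choice $w(t)\propto t^{-\theta}$, $\theta>-\alpha$, gives the two-parameter Poisson–Dirichlet, or Pitman–Yor, process. The choice $w(t)\propto e^{-\tau t}$, $\tau>0$, gives the normalized generalized gamma process, called normalized inverse Gaussian when $\alpha=1/2$.

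Let $Y_1,\dots,Y_n$ be a sample from $P$, with $K_n$ distinct values $Y_j^*$ of multiplicities $e_j$. In the Pitman–Yor case, Pitman [18] showed that, given the sample,

$$P=W_0P'+\sum_{j=1}^{K_n}W_j\delta_{Y_j^*},\qquad (W_j)\sim\text{Dirichlet}(\theta+\alpha K_n,\,e_1-\alpha,\dots,e_{K_n}-\alpha), \tag{1.2}$$

where $P'$ is an independent Pitman–Yor $(\alpha,\theta+\alpha K_n)$ process. A fraction of about $\alpha K_n/n$ of the posterior mass is thus returned to $H$. James [12] deduced that the posterior is consistent at discrete distributions and inconsistent at continuous ones other than $H$, and proved a functional central limit theorem. He pointed to the mixture models of Ishwaran and James [11] as the setting in which this prior may still be appropriate.

This paper treats that setting. The $Y_i$ are latent, and we observe $X_i$ with conditional density $\varphi(\cdot\mid Y_i)$. The prior on the density is the law of

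$$f(x)=\int\varphi(x\mid z)P(dz),$$

and $K_n$ is the number of clusters. Under the prior $K_n\sim(n/T)^\alpha$, and this power law is a main reason for preferring these priors to the Dirichlet process [5, 15]. We ask how fast the posterior contracts when the data are i.i.d. with density $f_0$, how many clusters it uses, and whether the bias in (1.2) persists. We answer these questions when the prior predictive distribution has much heavier tails than the data. This is the case for bounded data with a normal $H$, and for light-tailed data with a Student or normal–inverse-Wishart $H$.

Section 2 considers normal location mixtures on $\mathbb R^d$. Suppose that the best approximation of $f_0$ by $k$ components has Hellinger error $k^{-r+o(1)}$, and that $|\log w(t)|$ grows like $t^{b}$. Writing $h$ for the Hellinger distance, we prove that under the posterior

$$K_n=n^{\gamma+o(1)},\qquad nh^2(f,f_0)=n^{\gamma+o(1)},\qquad \gamma=\max\Big\{\frac1{2r+1},\frac{\alpha b}{\alpha+b}\Big\}. \tag{1.3}$$

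Extra clusters are therefore paid for, at the polynomial scale, one for one in estimation error. The Pitman–Yor process has $b=0$, so $\alpha$ disappears, and $\beta$-smooth densities are estimated adaptively at the rate $n^{-\beta/(2\beta+d)+o(1)}$. The normalized generalized gamma process has $b=1$ and is polynomially suboptimal for smooth densities. A normalized inverse Gaussian mixture, for instance, uses about $n^{1/3}$ clusters and contracts at rate $n^{-1/3}$ when the data are normal.

Section 3 shows that for Pitman–Yor mixtures on the line the functional Bernstein–von Mises theorem holds without bias correction if $1/2<r<\infty$, and fails if $r<1/2$.

Section 4 gives exact limits for the Pitman–Yor location–scale mixture with a normal–inverse-Wishart base measure on $\nu$ degrees of freedom, when $f_0$ has $k$ components. The $k$ largest atoms have the efficient normal limit of the $k$-component model, and

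$$\frac{K_n}{(\log n)^{(\nu-d+1)/2}}\ \text{ converges in law to a multiple of a gamma}(k+\theta/\alpha)\text{ variable}.$$

The growth of the number of clusters is set by a hyperparameter of the base measure, and not by $\alpha$.

The mechanism is that the first member of each cluster is a draw from the prior predictive distribution. If that distribution gives mass $\delta$ to a region containing no data, then $K$ clusters cost a factor $(1-\delta)^K$. The posterior avoids this cost by making $T$ large, which is cheap when $w$ decays polynomially and expensive when it decays exponentially.

For directly observed samples, the results of [12] were extended to Gibbs-type priors by De Blasi, Lijoi and Prünster [6], and to arbitrary true distributions by Franssen and van der Vaart [7], who identified the role of the condition $K_n=o(\sqrt n)$. The exponent $\alpha/(1+\alpha)$ occurs in that setting in Catalano and Lavenant [4].

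For mixtures, consistency follows from Lijoi, Prünster and Walker [16], and adaptive rates for finite and Dirichlet mixtures are in [13, 23]. The closest work on rates is Scricciolo [22]. She obtained upper bounds in $L^p$ on the line for Pitman–Yor and normalized inverse Gaussian mixtures. Her Pitman–Yor bounds are slower for $\alpha>0$ than for $\alpha=0$, and she expected this loss to be real. By (1.3), in Hellinger distance a polynomial loss occurs for the normalized inverse Gaussian prior and not for the Pitman–Yor prior.

Miller and Harrison [17] and Alamichel et al. [1] showed that $K_n$ does not consistently estimate a finite number of components, without determining its growth. Ascolani [2] studies concentration of the mixing measure in Dirichlet mixtures. The emptying of superfluous components in Section 4 has a finite-dimensional precedent in Rousseau and Mengersen [21].

We do not track logarithmic factors in (1.3), and we do not determine $K_n$ when the tail condition on $H$ fails.

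## 2. Contraction rates and the number of clusters

Let $P_0$ and $F$ be the distributions with densities $f_0$ and $f$, and let $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$. The kernel may depend on a parameter $\sigma$ that is a priori independent of $P$. Write $f_H=\int\varphi(\cdot\mid z)H(dz)$. An atom of $P$ is *occupied* if it equals some $Y_i$, and $M_n$ denotes the total weight of the unoccupied atoms.

We use two joint laws for the parameters, the latent variables and the data. The law $\mathbb Q_n$ is the one specified by the Bayesian model. Under $\mathbb P_n$ the data are i.i.d. $P_0$ and everything else is drawn from the posterior. "With high probability" (w.h.p.) means with $\mathbb P_n$-probability tending to one. For a random $A_n$, the statement $A_n\le n^{\gamma+o(1)}$ means that $A_n\le n^{\gamma+\eta}$ w.h.p. for every $\eta>0$. Lower bounds and equalities are read in the same way. Positive constants $c,C$ may change from line to line.

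The first three lemmas hold for any kernel. The first is a form of an argument of Barron [3].

**Lemma 2.1.** *Suppose that the prior gives probability at least $\pi_n$ to a set of densities $f$ with Kullback–Leibler divergence $KL(f_0,f)\le\Delta_n/n$. Then for every event $E$ and every $x>0$,*

$$\mathbb P_n(E)\le\frac{1+\Delta_n}{x}+\frac{e^x}{\pi_n}\,\mathbb Q_n(E).$$

*Proof.* Let $V$ be the average of $\sum_i\log(f_0/f)(X_i)$ over the prior conditioned on that set. The negative part of this log-likelihood ratio has $P_0^n$-mean at most 1, so $EV_+\le1+\Delta_n$. By Jensen's inequality the marginal density of the data is at least $\pi_ne^{-V}\prod_if_0(X_i)$. Hence $d\mathbb P_n/d\mathbb Q_n\le e^x/\pi_n$ on $\{V\le x\}$. Markov's inequality bounds the probability of $\{V>x\}$. □

**Lemma 2.2.** (i) *If $\int_Af_H\ge\delta$ for every $\sigma$, then*

$$\mathbb Q_n(K_n\ge k,\ \text{no }X_i\text{ lies in }A)\le e^{-k\delta}.$$

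(ii) *If $nm\ge2k$, then $\mathbb Q_n(K_n\le k,\ M_n\ge m)\le e^{-nm/8}$.*

*Proof.* Given $\sigma$ and the partition into clusters, the occupied atoms are i.i.d. $H$. So the first observations of the clusters are i.i.d. with density $f_H$, which gives (i).

For (ii), generate the sample from $P$ using independent uniform variables $U_i$, so that $Y_i$ is new exactly when $U_i\le M_{i-1}$. Since $M_i$ decreases in $i$, on $\{M_n\ge m\}$ we have $K_n\ge\#\{i\le n:U_i\le m\}$. Apply Chernoff's bound. □

The next lemma gives inequalities that hold directly under the posterior. Part (ii) uses the idea, employed in [17], of moving one observation to a new cluster.

**Lemma 2.3.** (i) *If $H(B)=\delta>0$, then*

$$\mathbb P_n\big(M_n\ge m,\ P(B)<\delta M_n/2\big)\le\frac4{\delta nm}.$$

(ii) *If $k\le n/4$ and $A>0$, then*

$$\mathbb P_n\big(K_n\le k,\ M_n\ge m,\ f(X_i)\le Af_H(X_i)\text{ for at least }n/2\text{ indices }i\big)\le\frac{4A(k+1)}{nm}.$$

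*Proof.* (i) Under $\mathbb Q_n$, given the partition, the unoccupied weights and their locations are independent of the data. It therefore suffices to work under $\mathbb Q_n$, conditionally on the partition, and to count only unoccupied atoms in $P(B)$. Let $S$ be the sum of the squares of their weights. Their locations are i.i.d. $H$, so Chebyshev's inequality bounds the probability by $4E(S/M_n)/(\delta m)$.

Now $E(S/M_n)$ is the mean weight of the next new atom found when sampling is continued. For a Gibbs-type prior, given $N$ draws forming $j$ clusters, the mean weight of a cluster of size $e$ is proportional to $e-\alpha$. A cluster of size one thus has mean weight at most $(1-\alpha)/(N-j\alpha)\le1/N$. Applying this at the time $N>n$ of the discovery gives $E(S/M_n)\le1/n$.

(ii) Fix $i$. Condition on the data, $\sigma$, all the weights, and the ranks and locations of the atoms chosen by the observations other than $i$. Let $K^i$ be the number of these atoms, $f^i$ their contribution to $f$, and $M^i$ the weight of the remaining atoms. The conditional odds that $i$ is alone in its cluster are $M^if_H(X_i)/f^i(X_i)$. They are at least $m/A$ on

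$$E_i=\{K^i\le k,\ M^i\ge m,\ f^i(X_i)\le Af_H(X_i)\}.$$

Consequently

$$\sum_i\mathbb P_n(E_i,\ i\text{ not alone})\le\frac Am\sum_i\mathbb P_n(K_n\le k+1,\ i\text{ alone})\le\frac{A(k+1)}m .$$

If $i$ is not alone, then $K^i=K_n$, $M^i=M_n$ and $f^i\le f$. So on the event in the statement at least $n/2-k\ge n/4$ of the events on the left occur. □

We also need the usual tests, in a form that ignores components far from the data.

**Lemma 2.4.** *Let $B_n$ be centered balls of radius $n^{o(1)}$ with $nP_0(B_n^c)\to0$, and fix $C_1$. Let $\mathcal D_n$ be the set of densities within $2m$, in $L^1(B_n)$, of a mixture of at most $k\le n$ normal densities whose covariance matrices have all eigenvalues at least $n^{-C_1}$. If $n\varepsilon^2\ge C(k\log n+nm)$, there are events $\Omega_n$, depending on the data only, such that $P_0^n(\Omega_n)\to1$ and $F^n(\Omega_n)\le e^{-cn\varepsilon^2}$ for all $f\in\m D_n$ with $h(f,f_0)\ge\varepsilon$.*

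*Proof.* Replace $f_0$ by its normalized restriction to $B_n$. This changes $P_0^n$ by $o(1)$ in total variation and Hellinger distances by $o(n^{-1/2})$. Collapse $B_n^c$ to a point, which now preserves Hellinger distances to $f_0$.

A normal law with a covariance eigenvalue above $n^4$ gives $B_n$ mass at most $1/n$, and so does any other normal law with mean of norm above $n^3$. The remaining admissible kernels have an $L^1$-net of radius $1/n$ and polynomial size. Rounding the weights, we find that $\mathcal D_n$ has a Hellinger net of radius $\varepsilon/4$ and size $n^{O(k)}$ on the collapsed space.

For each net point at distance at least $\varepsilon/2$ from $f_0$, there is a test of $f_0$ against the corresponding ball with both errors at most $e^{-cn\varepsilon^2}$ ([8], Appendix D). Let $\Omega_n$ be the event that all these tests accept. □

### *2.1. Normal location mixtures*

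Let $\varphi(x\mid z)=\phi_\sigma(x-z)$, where $\phi_\sigma$ is the $N(0,\sigma^2I_d)$ density. We make the following assumptions.

**(A1)** The weight $w$ is continuous and positive, $Ew(T)^p<\infty$ under (1.1) for some $p>1$, and $\log(2+|\log w(t)|)/\log t\to b\in[0,\infty)$ as $t\to\infty$.

**(A2)** $H$ has a density bounded below by $c\exp(-|z|^C)$. The prior of $\sigma$ has a continuous positive density on $(0,\infty)$, which near zero lies between $\exp(-C\sigma^{-d})$ and $\exp(-\sigma^{-c})$.

**(A3)** $f_0$ is bounded, and there are $1\le L_n=n^{o(1)}$ such that $nP_0(|x|>L_n)\to0$ and $H(|z|>2L_n)=n^{-o(1)}$.

An inverse gamma prior on $\sigma$ satisfies (A2). The tail conditions in (A3) hold whenever $f_0$ has compact support, and also when $f_0$ has exponential tails and $H$ has polynomial tails. By (A1) and Hölder's inequality, an event of probability $x$ under (1.1) has prior probability at most $Cx^c$. We use this without further comment.

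Put $B_n=\{|x|\le L_n\}$, and let

$$a_k=\inf\Big\{h(f_0,g):\ g=\sum_{j=1}^kp_j\phi_s(\cdot-z_j)\Big\},$$

the infimum being over probability vectors, locations and $s>0$. We need two facts about location mixtures.

**(F1)** If a $k$-component mixture is sufficiently close to $f_0$, then $ck^{-1/d}\le s\le C$. Indeed, the mixture puts half its mass on a set of volume $Cks^d$, while $f_0$ is bounded, and its density is at most $s^{-d}$.

**(F2)** Every location mixture with bandwidth $s$ is within $1/n$, in $L^1(B_n)$, of one with the same bandwidth and at most $(1+1/s)^dn^{o(1)}$ components. To see this, merge the mixing mass beyond radius $L_n+s\log n$ into one distant atom. Then use the moment matching bound of [23], Theorem B1: a mixing measure on a ball of radius $R\ge s$ can be replaced by one with $C\{(R/s)\log(1/\varepsilon)\}^d$ atoms, with $L^1$ error at most $\varepsilon$.

The $\beta$-smooth densities of [13, 23] satisfy $a_k\le k^{-\beta/d+o(1)}$. Equality holds if the Fourier transform also satisfies $\sup_{|\omega|>t}|\hat f_0(\omega)|\ge t^{-\beta-o(1)}$, because by (F1) the transform of a good approximation is negligible beyond frequency $k^{1/d}\log k$. Below, $r=\infty$ means that $a_k$ decays faster than every power.

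**Theorem 2.1.** *Assume* (A1)–(A3) *and $a_k\le k^{-r+o(1)}$ for some $r\in(0,\infty]$. Put*

$$\gamma_0=\frac{\alpha b}{\alpha+b},\qquad\gamma=\max\Big\{\frac1{2r+1},\gamma_0\Big\}.$$

(i) *We have $K_n\le n^{\gamma+o(1)}$ and $nh^2(f,f_0)\le n^{\gamma+o(1)}$.*

(ii) *Both bounds are equalities if $\gamma=\gamma_0>0$. They are also equalities if $\gamma=1/(2r+1)>0$ and $a_k=k^{-r+o(1)}$.*

(iii) *If the prior density of $\sigma$ is at most $\exp(-c\sigma^{-d})$ near zero, the bound on $h$ in* (i) *holds without the condition on $H$ in* (A3).

*Proof.* As in Lemma 2.4, replace $f_0$ by its normalized restriction to $B_n$. Then

$$F(B_n^c)\le h^2(f,f_0). \tag{2.1}$$

*Step 1: prior mass.* We show that for every fixed $\eta>0$,

$$\mathbb Q_n(E_n)\le\exp(-n^{\gamma+\eta})\quad\text{implies}\quad\mathbb P_n(E_n)\to0. \tag{2.2}$$

Take $0<\eta'<\min(\eta,1-\gamma)$ and $k=\lceil n^{\gamma+\eta'}\rceil$. There is a $k$-component mixture $f^*$ with $h^2(f_0,f^*)\le Ck/n$, and its bandwidth $s$ satisfies (F1). We modify it as follows.

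- Delete the atoms beyond radius $L_n+\log n$ and renormalize. This lowers $\int\sqrt{f_0f^*}$ by at most $1/n$.
- Add the points of an $s$-net of $B_n$ as atoms, and spread total weight $1/n$ uniformly over all the atoms.

The new $f^*$ has $kn^{o(1)}$ atoms $z_j$, with weights $p_j\ge n^{-2}$. It satisfies $f^*\ge cn^{-2}$ on $B_n$ and $h^2(f_0,f^*)\le Ck/n$. The inequality $KL(f_0,f^*)\le Ch^2(f_0,f^*)(1+\log\|f_0/f^*\|_\infty)$, from [8], Appendix B, gives $KL(f_0,f^*)\le Ck(\log n)/n$.

Divide $\mathbb R^d$ into cubes of side $n^{-4}$. Moving an atom within its cube, or increasing $s$ by a factor at most $1+n^{-2}$, multiplies its kernel on $B_n$ by at least $1-C/n$. In particular we may assume that the $z_j$ lie in distinct cubes.

Let $t=n^{\alpha/(\alpha+b)}$, so that $t^b=(n/t)^\alpha=n^{\gamma_0}$. Consider the event that

- $\sigma\in[s,s(1+n^{-2})]$;
- for each $j$, exactly one Poisson point has its jump in $[tp_j,tp_j(1+n^{-2})]$ and its location in the cube of $z_j$;
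- all other jumps sum to at most $y=(t/n)^{1-\alpha}=tn^{\gamma_0-1}$.

On this event $f\ge(1-Cn^{\gamma_0-1})f^*$ on $B_n$, so $nKL(f_0,f)\le kn^{o(1)}$.

The first requirement has probability at least $\exp(-Ck)$. Each box in the second has intensity at least $\exp(-n^{o(1)})$, and their total intensity is bounded. So under (1.1) the second has probability at least $\exp(-kn^{o(1)})$. The third is independent of it and, by the left tail of the stable law [26], has probability at least

$$\exp(-Cy^{-\alpha/(1-\alpha)})=\exp(-Cn^{\gamma_0}).$$

Finally $T\in[t,3t]$ on the event, so $w(T)\ge\exp(-n^{\gamma_0+o(1)})$. Its prior probability is therefore at least $\exp(-kn^{o(1)})$, and Lemma 2.1 gives (2.2).

*Step 2: upper bounds.* A normal law centered outside $B_n$ gives $B_n^c$ mass at least $1/2$. So Lemma 2.2(i) applies to $A=B_n^c$ with $\delta=n^{-o(1)}$. The two parts of that lemma and (2.2) give

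$$K_n\le n^{\gamma+o(1)},\qquad M_n\le n^{\gamma-1+o(1)}. \tag{2.3}$$

By (A2) and (2.2), $\sigma\ge n^{-C}$ w.h.p. The occupied atoms, renormalized, form a $K_n$-component mixture within $2M_n$ of $f$ in $L^1$. Lemma 2.4 and (2.2) now prove (i).

Step 1 did not use the condition on $H$ in (A3). Under the hypothesis of (iii), (2.2) gives $\sigma^{-d}\le n^{\gamma+o(1)}$. We may then use (F2) in place of (2.3) when applying Lemma 2.4. This proves (iii).

*Step 3: lower bounds.* Let $\gamma>0$. Lemma 2.3(i) with $B=\{|z|>2L_n\}$, together with (2.1), shows that w.h.p.

$$M_n\ge n^{\gamma/2-1}\quad\text{implies}\quad h^2(f,f_0)\ge\tfrac14H(B)M_n=n^{-o(1)}M_n. \tag{2.4}$$

Suppose first that $\gamma=1/(2r+1)$ and $a_k=k^{-r+o(1)}$. We have

$$a_{K_n}\le h(f,f_0)+\sqrt{2M_n}+o(n^{-1/2}).$$

The right side is at most $n^{-r\gamma+o(1)}$ by Step 2, so $K_n\ge n^{\gamma-o(1)}$. The left side is at least $n^{-r\gamma-o(1)}$ by (2.3). With (2.4), this gives $h^2(f,f_0)\ge n^{-2r\gamma-o(1)}=n^{\gamma-1-o(1)}$.

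Suppose next that $\gamma=\gamma_0>0$, so that $1/\gamma=1/\alpha+1/b$. Continuity and integrability force $w(t)=\exp(-t^{b+o(1)})$. Fix $\eta>0$ and let $k=\lceil n^{\gamma+\eta}\rceil$. By (2.2), w.h.p. $T\le k^{1/b}$.

For a suitable $c$, the number of jumps above $ck^{-1/\alpha}$ is Poisson with mean $4k$ under (1.1). By (2.2) it is at least $2k$ w.h.p., and by (2.3) at least $k$ of these atoms are unoccupied. Hence $M_n\ge ck^{1-1/\alpha-1/b}$ w.h.p. Since $\eta$ is arbitrary,

$$M_n\ge n^{\gamma-1-o(1)},$$

and (2.4) gives the lower bound on $h$.

The lower bound on $K_n$ follows from Lemma 2.3(ii), once we check that w.h.p. $f(X_i)\le Cf_H(X_i)$ for at least half the indices. By Step 2 and (F1), w.h.p. $(\log n/n)^{1/d}\le\sigma\le C$. Thus $f_H\ge c$ on a fixed ball containing nine tenths of the data. Since $f_0$ is bounded, Chernoff's bound shows that w.h.p. each cube in a grid of side $(\log n/n)^{1/d}$ contains at most $C\log n$ observations. Then

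$$\frac1n\sum_if(X_i)\le\sup_z\frac1n\sum_i\phi_\sigma(X_i-z)\le C,$$

so $f(X_i)\le10C$ for nine tenths of the indices. □

## 3. A functional Bernstein–von Mises theorem

We return to the Pitman–Yor prior. If $K_n$ had its prior order $n^\alpha$, the term $W_0P'$ in (1.2) would be larger than $n^{-1/2}$ whenever $\alpha>1/2$. Theorem 2.1 shows that the relevant threshold concerns $f_0$ instead.

Let $d=1$, and let $\mathcal F$ be the class of functions bounded by 1 with Lipschitz constant at most 1. Under (A3), $P_0$ has all moments, so $\mathcal F$ is $P_0$-Donsker ([24], Chapter 19). Write $P_n$ for the empirical measure of the data and $\mathbb G_{P_0}$ for the $P_0$-Brownian bridge.

**Theorem 3.1.** *Consider the location mixture on the line with a Pitman–Yor prior, $0<\alpha<1$ and $\theta>-\alpha$. Assume* (A2), (A3) *and $a_k=k^{-r+o(1)}$ with $0<r<\infty$. If $r>1/2$, then conditionally on the data, in probability,*

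$$\sqrt n(F-P_n)\rightsquigarrow\mathbb G_{P_0}\quad\text{in }\ell^\infty(\mathcal F).$$

*If $r<1/2$, then $\sqrt n\sup_{g\in\mathcal F}|(F-P_n)g|\to\infty$ in $\mathbb P_n$-probability.*

*Proof.* Here $\gamma=1/(2r+1)$ and $K_n=n^{\gamma+o(1)}$. Given the data, $\sigma$ and the $Y_i$, the law of $P$ is (1.2), with $W_0=M_n$. Hence $M_n=n^{\gamma-1+o(1)}$.

Suppose that $r<1/2$, so $\gamma>1/2$. Take $g(x)=\min\{1,\operatorname{dist}(x,B_n)\}$. W.h.p. $P_ng=0$, whereas Lemma 2.3(i) gives

$$Fg\ge\tfrac12P(|z|>2L_n)\ge n^{\gamma-1-o(1)}.$$

This proves the second assertion.

Suppose now that $r>1/2$. Represent the weights in (1.2) by independent gamma variables. Delete the one belonging to $W_0$, and add an independent gamma$(\alpha)$ variable to each of the others. This couples $P$, with total variation error $O_P(K_n/n)=o_P(n^{-1/2})$, to $\sum_iV_i\delta_{Y_i}$. Here $V$ is uniform on the simplex and independent of the data, $\sigma$ and the $Y_i$. Therefore, uniformly over $\mathcal F$,

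$$(F-P_n)g=\sum_i(V_i-n^{-1})g(X_i)+\sum_iV_i\{g*\phi_\sigma(Y_i)-g(X_i)\}+o_P(n^{-1/2}).$$

The first sum is the Bayesian bootstrap process. Multiplied by $\sqrt n$, it converges conditionally to $\mathbb G_{P_0}$ over every bounded Donsker class [20].

By (2.1), $F(B_n^c)=o_P(n^{-1/2})$, so in the second sum we may take $g$ constant on each side of $B_n$. Integration by parts bounds that sum by

$$A=\int_{B_n}\Big|\sum_iV_i\Big\{\Phi\Big(\frac{t-Y_i}\sigma\Big)-1(X_i\le t)\Big\}\Big|\,dt,$$

where $\Phi$ is the standard normal distribution function. It remains to show that $\sqrt nA\to0$.

By (F2) and Theorem 2.1, $a_k\le n^{-r\gamma+o(1)}$ for some $k\le(1+1/\sigma)n^{o(1)}$. It follows that $\sigma\le n^{-\gamma+o(1)}$. So the event

$$E=\{\sigma\le n^{-2\gamma/3},\ |V|_2^2\le3/n\}$$

holds w.h.p.

Under $\mathbb Q_n$, given $\sigma$, $V$ and the $Y_i$, we have $X_i=Y_i+\sigma N_i$ with independent standard normal $N_i$. As a function of $(N_i)$, $A$ has Euclidean Lipschitz constant at most $\sigma|V|_2$. By the Cauchy–Schwarz inequality, its conditional mean is at most $C|V|_2\sqrt{L_n\sigma}$. Gaussian concentration gives, for fixed $\varepsilon>0$ and large $n$,

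$$\mathbb Q_n(E,\ \sqrt nA>\varepsilon)\le\exp(-c\varepsilon^2n^{4\gamma/3}).$$

Now apply (2.2). □

## 4. Asymptotic behavior of the conjugate Pitman–Yor mixture

In this section $z=(m,\Sigma)$, and $\varphi(\cdot\mid z)$ is the $N(m,\Sigma)$ density on $\mathbb R^d$. The prior is Pitman–Yor with $0<\alpha<1$ and $\theta>-\alpha$. Under $H$, the matrix $\Sigma^{-1}$ is Wishart with $\nu>d-1$ degrees of freedom and positive definite scale matrix $\Psi^{-1}$, and $m\mid\Sigma\sim N(m_0,\lambda\Sigma)$ with $\lambda>0$. Put

$$\kappa=(\nu-d+1)/2.$$

When $d=1$, this is the shape parameter of the inverse gamma law of the variance.

Write $f_\vartheta=\sum_{j=1}^kp_j\varphi(\cdot\mid z_j)$, where the parameter $\vartheta$ collects the weights and the $z_j$ and has dimension $D$. We assume that $f_0=f_{\vartheta_0}$, with positive weights $p_j^0$ and distinct $z_j^0=(m_j^0,\Sigma_j^0)$.

Finite normal mixtures are identifiable [25]. Normal densities at distinct parameters, together with their first derivatives in the parameters, are linearly independent [10]. In particular the Fisher information $I_0$ at $\vartheta_0$ is nonsingular. Let

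$$\hat\vartheta_n=\vartheta_0+n^{-1}I_0^{-1}\sum_i\nabla_\vartheta\log f_{\vartheta_0}(X_i).$$

The data fill approximately the set $\sqrt{2\log n}\,\mathcal E$, where $\mathcal E=\bigcup_j\{x:x^\top(\Sigma_j^0)^{-1}x\le1\}$. Define

$$q_t(z)=\int_{(t\mathcal E)^c}\varphi(x\mid z)\,dx,\qquad\delta(t)=\int q_t^\alpha\,dH.$$

**Lemma 4.1.** *The limit $c_0=\lim_{t\to\infty}t^{2\kappa}\delta(t)$ exists and lies in $(0,\infty)$.*

*Proof.* Let $l_1<\dots<l_d$ be the eigenvalues of $\Sigma^{-1}$, with eigenvectors $v_i$. With respect to Lebesgue and Haar measure, their density is proportional to

$$\prod_il_i^{\kappa-1}\prod_{i<j}(l_j-l_i)\exp\{-\operatorname{tr}(\Psi\Sigma^{-1})/2\}.$$

A draw from the kernel is $m_0+\sum_il_i^{-1/2}(\sqrt\lambda\,\xi_i+\xi_i')v_i$, where $\xi,\xi'$ are independent standard normal vectors and $\xi$ determines $m$. Substitute $l_1=s/t^2$, which produces the factor $t^{-2\kappa}$. With $s$ and the other variables fixed, $q_t$ tends to

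$$\Pr\{s^{-1/2}(\sqrt\lambda\,\xi_1+\xi_1')v_1\notin\mathcal E\mid\xi_1\}>0.$$

By Jensen's inequality, the average of $q_t^\alpha$ over $\xi$ is at most $Ce^{-cs}$ for large $t$. The product of differences is bounded by a polynomial in $l_2,\dots,l_d$. Dominated convergence gives the result. □

**Theorem 4.1.** *Let $\vartheta$ consist of the $k$ largest atoms of $P$, with their weights renormalized, and labelled so as to be closest to $\vartheta_0$.*

(i) *The posterior law of $\sqrt n(\vartheta-\hat\vartheta_n)$ converges to $N(0,I_0^{-1})$ in total variation, in probability.*

(ii) *The other atoms have total weight $O_P\{(\log n)^{\kappa/\alpha}/n\}$.*

(iii) *The posterior law of $c_0K_n/(2\log n)^\kappa$ converges weakly, in probability, to the gamma law with shape $k+\theta/\alpha$ and unit scale.*

*Proof.* The symbol $\ell$ denotes a fixed power of $\log n$, which may increase from line to line. Put

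$$t^\pm=\sqrt{2\log n}\,\{1\pm(\log n)^{-1/4}\},\qquad q^\pm=q_{t^\pm}.$$

By normal tail bounds, the event $\Omega=\{X_i\in t^+\mathcal E\text{ for all }i\}$ has probability tending to one. Also

$$nf_0\ge\exp\{c(\log n)^{3/4}\}\quad\text{on }t^-\mathcal E. \tag{4.1}$$

We use the Mecke formula ([14], Theorem 4.4). Under (1.1), summing over ordered $k$-tuples of distinct atoms amounts to integrating them against the $k$-fold intensity, with the other atoms forming an independent copy $\mu'$ of $\mu$. Let $T'$ be the total mass of $\mu'$ and $R$ the sum of the $k$ chosen jumps. In the coordinates $(R,\vartheta)$, the $k$-fold intensity is

$$\varpi(\vartheta)R^{-k\alpha-1}\,dR\,d\vartheta, \tag{4.2}$$

with $\varpi$ continuous and positive. The prior carries a further factor proportional to $(R+T')^{-\theta}$.

*Step 1: a first localization.* On the set

$$\{|\vartheta-\vartheta_0|\le n^{-1/2},\ n\le R\le2n,\ T'\le1\}$$

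we have $f\ge(1-1/n)f_\vartheta$, so $KL(f_0,f)\le C/n$. By (4.2), this set has prior probability at least $c\pi_n$, where $\pi_n=n^{-D/2-k\alpha-\theta}$. By Lemma 2.1, events of $\mathbb Q_n$-probability $o(\pi_n)$ may be discarded.

For $s>0$, Hölder's inequality gives

$$\mathbb Q_n(\Omega,\ T\le s)\le E\big[w(T)e^{-n\mu(q^+)/s}\big]\le C\exp\{-c\,\delta(t^+)(n/s)^\alpha\}.$$

Hence $T\ge n/\ell$ w.h.p., by Lemma 4.1. For sufficiently large constants $C$ and $N$, Poisson tail bounds show that each of the following fails with prior probability $o(\pi_n)$:

- the jumps below 1 sum to at most $C\log n$;
- at most $C\log n$ jumps exceed 1, and their covariance matrices have eigenvalues at least $1/n$;
- at most $N$ jumps exceed $n^{1/4}$.

Lemma 2.4 now gives $h(f,f_0)\le\ell/\sqrt n$ w.h.p. Moreover, all but $N$ atoms together carry weight at most $\ell n^{-3/4}$.

*Step 2: only $k$ atoms are large.* If mixtures with at most $N$ components converge to $f_0$ in $L^1$, then their mixing measures converge weakly to the true one. Indeed, along a subsequence the weights converge, and each component either converges or leaves every compact set of parameters. In the latter case it becomes singular to $f_0$, so its weight tends to zero. Identifiability then determines the limit.

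Fix disjoint small closed balls $U_j$ around the $z_j^0$, and put $c_1=\min_jp_j^0/(2N)$. By the preceding paragraph, w.h.p. each $U_j$ contains an atom of weight at least $c_1$. For any such choice of $k$ atoms, $c_1T\le R\le T$, and the parameter lies in

$$\Theta=\{\vartheta:\ p_j\ge c_1,\ z_j\in U_j\text{ for all }j\}.$$

On this compact set, identifiability and linear independence give $\|f_\vartheta-f_{\vartheta'}\|_1\ge c|\vartheta-\vartheta'|$. So, given $R$ and $\mu'$, the set of $\vartheta\in\Theta$ with $h(f,f_0)\le\ell/\sqrt n$ has diameter $O(\ell/\sqrt n)$.

By (4.2), the prior probability that $T\ge n/\ell$, that $h(f,f_0)\le\ell/\sqrt n$, and that some such choice has $T'>n^{1/4}$ is at most

$$C\Big(\frac\ell{\sqrt n}\Big)^D\Pr(T'>n^{1/4})\int_{c_1n/\ell}^\infty R^{-k\alpha-\theta-1}\,dR\le\ell\,n^{-\alpha/4}\pi_n.$$

This is $o(\pi_n)$. When $T'\le n^{1/4}$ we have $\|f-f_\vartheta\|_1\le\ell n^{-3/4}$. With $u=n/R$, the posterior therefore concentrates on

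$$S_n=\{|\vartheta-\vartheta_0|\le\ell/\sqrt n,\quad u\le\ell,\quad T'\le n^{1/4}\}.$$

We take the power in $\ell$ greater than $\kappa/\alpha$. On $S_n$ the chosen atoms are the $k$ largest, so the Mecke formula counts each configuration exactly once.

*Step 3: factorization of the posterior.* Put $g=\int\varphi(\cdot\mid z)\mu'(dz)$. Let $\Lambda$ be the product of $u^{k\alpha+\theta-1}du$ and the law of $\mu'$. With respect to $d\vartheta\,d\Lambda$, the posterior density on $S_n$ is proportional to $\varpi(\vartheta)\prod_if_\vartheta(X_i)$ times

$$L_\vartheta=\Big(1+\frac{uT'}n\Big)^{-n-\theta}\prod_i\Big(1+\frac{u\,g(X_i)}{nf_\vartheta(X_i)}\Big).$$

The gradient of $\log f_\vartheta(x)$ is $O(1+|x|^2)$ on $\Theta$. So on $\Omega\cap S_n$ we have $|f_0(X_i)/f_\vartheta(X_i)-1|\le\zeta$, where $\zeta=\ell/\sqrt n$. On $S_n$, both $(uT')^2/n$ and $\zeta uT'$ tend to zero uniformly. It follows that $(1-o(1))L^-\le L_\vartheta\le(1+o(1))L^+$ on $\Omega\cap S_n$, where

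$$L^\pm=e^{-uT'}\prod_i\Big(1+(1\pm\zeta)\frac{u\,g(X_i)}{nf_0(X_i)}\Big)\,1(u\le\ell,\ T'\le n^{1/4}).$$

We compare $L^\pm$ with $L^*=\exp\{-u\mu'(q^+)\}$, which does not involve the data. The mean of $L^*$ over $\mu'$ is $\exp\{-\delta(t^+)u^\alpha\}$, so $L^*d\Lambda$ can be normalized to a probability measure $\Lambda^*$. Under $\Lambda^*$,

$$\delta(t^+)u^\alpha\sim\text{gamma}(k+\theta/\alpha). \tag{4.3}$$

Given $u$, the measure $\mu'$ is obtained from (1.1) by retaining each point $(J,z)$ with probability $e^{-uJq^+(z)}$. In particular $T'=O_P(1)$. Also $\|g\|_\infty=O_P(1)$, because $\int(\det\Sigma)^{-\alpha/2}dH<\infty$.

For an upper bound, integrate over the data:

$$E_{P_0^n}[L^+1_\Omega]\le(1+o(1))L^*. \tag{4.4}$$

Indeed, each factor in the product has integral at most $1+(1+\zeta)u\{T'-\mu'(q^+)\}/n$ against $f_0$ over $t^+\mathcal E$.

For a lower bound, work under $P_0^n\otimes\Lambda^*$. Put

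$$A_i=\frac{u\,g(X_i)}{nf_0(X_i)}1(X_i\in t^-\mathcal E),\qquad y=\sup_{t^-\mathcal E}\frac{u\,g}{nf_0}.$$

By (4.1) and (4.3), $y\to0$ and $(y+\zeta)uT'\to0$ in probability. Given $(u,\mu')$, the sum $\sum_iA_i$ has mean $u\{T'-\mu'(q^-)\}$ and variance at most $yuT'$. Since $\log\{1+(1-\zeta)A_i\}\ge(1-\zeta-y)A_i$, we obtain

$$\log(L^-/L^*)\ge-u\mu'(q^--q^+)-o_P(1).$$

Here $q^-\ge q^+$, and

$$E_{\Lambda^*}\big[e^{-u\mu'(q^--q^+)}\mid u\big]=\exp\big[-u^\alpha\{\delta(t^-)-\delta(t^+)\}\big].$$

This tends to one in probability, by (4.3) and Lemma 4.1. Hence $L^-/L^*\ge1-o_P(1)$.

Nonnegative variables that are at least $1-o_P(1)$ and have mean at most $1+o(1)$ converge to 1 in $L^1$. Since $L^-\le L^+$, (4.4) shows that this applies to both $1_\Omega L^\pm/L^*$. Consequently the posterior is within $o_P(1)$, in total variation, of the product of $\Lambda^*$ and the law with density proportional to

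$$\varpi(\vartheta)\prod_if_\vartheta(X_i)\,1(|\vartheta-\vartheta_0|\le\ell/\sqrt n).$$

The parametric Bernstein–von Mises theorem ([24], Theorem 10.1) applies to the smooth, identifiable model on the compact set $\Theta$, and gives (i). The remaining weight is at most $uT'/n$, so (4.3) gives (ii).

*Step 4: the number of clusters.* We may work under the product law just obtained. Given the parameters and the data, the observations choose their atoms independently. Observation $i$ chooses an atom $(J,z)$ of $\mu'$ with probability

$$\frac{J\varphi(X_i\mid z)}{Rf_\vartheta(X_i)+g(X_i)}.$$

Regard the $k$ large atoms as a single choice, which changes the count by at most $k$. On $\Omega$, replacing $f_\vartheta$ by $f_0$ changes the joint law of the choices in total variation by at most

$$C\zeta\sum_i\frac{u\,g(X_i)}{nf_0(X_i)}=O_P(\zeta uT')=o_P(1).$$

After this replacement, integrate out the data. Given $(u,\mu')$, the choices are then i.i.d., and the probability of $(J,z)$ lies between

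$$(1-y)\{1-q^-(z)\}\,uJ/n\qquad\text{and}\qquad uJ/n.$$

The occupancy indicators are negatively correlated, so the number of occupied atoms of $\mu'$ has conditional variance at most its conditional mean. That mean lies between

$$(1-y)\sum_{(J,z)}\big(1-e^{-uJ\{1-q^-(z)\}}\big)\qquad\text{and}\qquad(1+o_P(1))\sum_{(J,z)}\big(1-e^{-uJ}\big).$$

Given $u$, these two Poisson sums have expectations

$$u^\alpha\!\int\{(q^++1-q^-)^\alpha-(q^+)^\alpha\}\,dH\qquad\text{and}\qquad u^\alpha\!\int\{(q^++1)^\alpha-(q^+)^\alpha\}\,dH,$$

and their variances are at most their expectations. Since $q^\pm\to0$ pointwise, both integrals tend to one. Since $u\to\infty$ in probability, Chebyshev's inequality gives $K_n/u^\alpha\to1$ in $\mathbb P_n$-probability.

By Step 3, the posterior law of $\delta(t^+)u^\alpha$ converges to the gamma law in (4.3). Finally $\delta(t^+)\sim c_0(2\log n)^{-\kappa}$, which proves (iii). □
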